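# COARSENING AND JAM OUTFLOW IN A RANDOM ENVIRONMENT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-range process on $\mathbf Z^d$ with independent random site rates, started above its critical density. This includes the totally asymmetric exclusion process in which every particle has its own random rate. We prove that the number of jumps out of a site is given, up to a smaller error, by an optimal stopping problem in the frozen environment. For nearest neighbor jumps in one dimension we deduce the scaling limit of the condensates. It is ballistic aggregation when there is a drift, as proposed by Krug and Ferrari, and it is given by a Poisson convex hull when there is none. For transient jumps in higher dimensions, the mass of a condensate is asymptotically an explicit function of its rate. We also find the limit law of the outflow from a jam for every tail exponent of the rates, including those for which its order of magnitude was open.

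2020 *Mathematics Subject Classification.* Primary 60K35. Secondary 60K37, 60K25, 82C22.

*Keywords:* zero-range process, particlewise disorder, coarsening, optimal stopping, queues in series.

## 1. Introduction

Cars of different top speeds on a single lane gather into platoons, which merge as time goes on. Newell [New] described this by points that move with random constant velocities until they catch up with a slower point. This *ballistic aggregation* can be analyzed by extreme value statistics ([BKR]). The basic stochastic model is the totally asymmetric exclusion process with a random rate attached to each particle ([BFL], [KF], [Eva]). If slow particles are rare enough, it has no equilibrium at low density, and the surplus empty space condenses in front of them. Two questions arise: (1) on what scale, and in what pattern, do the condensates grow, and (2) how many particles leave a jam at more than the minimal speed?

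We treat the first question for a general zero-range process. There are $\eta_t(x)$ particles at $x\in\mathbf Z^d$, and one of them jumps to $y$ at rate
$$p_x\,g(\eta_t(x))\,\pi(y-x).$$
The probability kernel $\pi$ has finite support, which generates the group $\mathbf Z^d$ and does not contain $0$. Its drift is $b=\sum_y y\pi(y)$. The function $g\le1$ is nondecreasing, with $g(0)=0<g(1)$ and $\sup_n n(1-g(n))<\infty$. The rates $p_x\in(c,1]$, where $c>0$, are independent, with a common distribution function $F$ such that
$$F(c+s)\sim\kappa s^\gamma\quad\text{as }s\downarrow0,\qquad \kappa,\gamma>0.\tag{1.1}$$
The *height* $h_t(x)$ is the number of jumps out of $x$ up to time $t$. The exclusion process is the case $d=1$, $\pi(1)=1$, $g(n)=1_{\{n>0\}}$. There $\eta_t(x)$ is the gap in front of car $x$, and $h_t(x)$ is its displacement.

Write $\langle\,\cdot\,\rangle$ for the average over a rate $p$ with distribution $F$. For $0\le z<1$, let $\theta_z$ be the law on $\mathbf Z_+$ with weights proportional to $z^n/(g(1)\cdots g(n))$, and let $R(z)$ be its mean. The critical density
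$$\rho_c=\langle R(c/p)\rangle$$
is finite exactly when $\gamma>1$. For the exclusion process it equals $\langle c/(p-c)\rangle$. In Theorems 1–3 we assume that $\gamma>1$, and that $\eta_0$ is stationary, ergodic and independent of the rates, with finite density $\rho$ satisfying
$$a:=\rho-\rho_c>0.\tag{1.2}$$

In one dimension, local convergence to the critical equilibrium ([AFGL]) and hydrodynamic limits ([SK], [BMRS]) are known for asymmetric jumps. These do not resolve individual condensates. Krug and Ferrari [KF] proposed that the platoons behave as in ballistic aggregation, on the length scale $t^{\gamma/(\gamma+1)}$; see also [Kru] and [JB]. For symmetric jumps, Barma and Jain [BJ] predicted the dynamic exponent $2+1/\gamma$ when $\gamma>2$.

The closest rigorous work that we know is by Grigorescu, Kang and Seppäläinen [GKS], for the exclusion process. For $\gamma>1$ they proved that $h_t(0)-ct$ and the outflow from a jam have order $t^{\gamma/(\gamma+1)}$, with upper and lower distributional bounds that do not match. For $\gamma\le1$ their bounds on the outflow have different exponents.

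Our approach to question (2) comes from the work of Gravner, Tracy and Widom [GTW1] on oriented digital boiling, continued in [GTW2]. Their model is solvable for every frozen choice of parameters. They use this to replace the height by an explicit function of the environment, with an error smaller than the fluctuations of that function, and then read off the limit law from the environment alone. They also use the symmetry of the frozen law to sort the parameters. Our treatment of question (1) resembles the first device, with Jackson's product formula in place of their determinant. We apply both devices to question (2).

The scales $M$ and $H$ are as follows.

| Kernel | $M$ | $H$ |
|---|---|---|
| transient ($b\ne0$ or $d\ge3$) | $t^{\gamma/(\gamma+1)}$ | $M$ |
| $d=1$, $b=0$ | $t^{\gamma/(2\gamma+1)}$ | $M^2$ |
| $d=2$, $b=0$ | $(t/\log t)^{\gamma/(\gamma+1)}$ | $M\log t$ |

In each case $\delta:=H/t=M^{-1/\gamma}$, so the sites with $p_x\le c+\delta$ have density of order $1/M$.

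Let $Y$ be the reversed random walk, with transition operator $Qf(x)=\sum_y\pi(y)f(x-y)$. Let $E_x$ be its expectation from $x$, with the rates frozen. Our function of the environment is
$$V_t(x)=\inf_T E_x\big[\,t(p_{Y_T}-c)+aT\,\big],\tag{1.3}$$
where $T\ge0$ ranges over stopping times of finite mean.

**Theorem 1.** *As $t\to\infty$,*
$$\frac{h_t(0)-ct-V_t(0)}{H}\to0\quad\text{in probability}.$$
*Moreover, both $V_t(0)/H$ and $H/V_t(0)$ are tight.*

In one dimension $V_t/H$ remains random. Suppose that $\pi(\pm1)=(1\pm b)/2$ with $0\le b\le1$. Let $\Pi$ be a Poisson process on $\mathbf R\times(0,\infty)$ with intensity $\kappa\gamma v^{\gamma-1}\,dy\,dv$. For $s>0$ and $b>0$, put
$$\Phi_s(x)=\max\{ay-bsv:(y,v)\in\Pi,\ y\le x\}.$$
For $b=0$, let $C_s$ be the greatest convex function below the points $(y,sv+ay^2)$, $(y,v)\in\Pi$, and let $\Phi_s$ be half of its right derivative. In both cases $\Phi_s$ is a nondecreasing step function.

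**Theorem 2.** *For these kernels, the random measures $I\mapsto M^{-1}\sum_{x\in MI}\eta_{st}(x)$ converge in law to $\rho_c\,dx+d\Phi_s$. The convergence is in the vague topology, jointly for finitely many $s$.*

*If $b>0$, each atom comes from a single site: the points $(x/M,\eta_{st}(x)/M)$ converge in law, on $\mathbf R\times(0,\infty)$, to the locations and sizes of the jumps of $\Phi_s$. In this case, for $z>0$,*
$$P\big(h_t(0)-ct>zM\big)\to\exp\Big(-\frac{\kappa b\,z^{\gamma+1}}{(\gamma+1)a}\Big).$$

When $b=1$, let the point labelled $y$ start at $-ay$ with velocity $v$, and forbid it to pass points with smaller labels. Its position at time $s$ is $-\Phi_s(y)$. Theorem 2 therefore proves the Krug–Ferrari picture. When $b=0$, it gives the exponent $2+1/\gamma$ for all $\gamma>1$.

In higher dimensions the environment averages out.

**Theorem 3.** *Assume that $d\ge2$ and that $Y$ is transient, with escape probability $q$. Let*
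$$z_*=\Big(\frac{(\gamma+1)a}{q\kappa}\Big)^{1/(\gamma+1)}.$$
*Then $(h_t(0)-ct)/M\to z_*$ in probability. If $p_0$ is set equal to $c+v\delta$, with $v>0$ fixed, then*
$$\eta_t(0)/M\to q\,(z_*-v)^+\quad\text{in probability}.$$

Since $\int_0^\infty q(z_*-v)^+\kappa\gamma v^{\gamma-1}dv=a$, these condensates account for the whole excess density.

For question (2), consider the exclusion process in which particle $k\ge1$ starts at $1-k$ and has rate $p_k$. Let $X_t$ be the number of particles strictly to the right of $ct$ at time $t$. Let $B_j$ be independent standard Brownian motions, and let $\Gamma_1<\Gamma_2<\cdots$ be an independent unit Poisson process on $(0,\infty)$. Put
$$Z=\sup_{k\ge1}\ \sup_{0=s_0\le\dots\le s_k=1}\ \frac{\sum_{j\le k}\big(B_j(s_j)-B_j(s_{j-1})\big)}{\sum_{j\le k}\Gamma_j^{1/\gamma}(s_j-s_{j-1})}.$$

**Theorem 4.** *Let $x>0$ and $t\to\infty$.*

*(i) If $\gamma>1$, then $P\big(X_t\ge xt^{\gamma/(\gamma+1)}\big)\to\exp\big(-\kappa(1+\rho_c)^\gamma x^{\gamma+1}\big)$.*

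*(ii) If $\gamma=1$, then $P\big(X_t\ge x\sqrt{t/\log t}\,\big)\to\exp(-c\kappa^2x^2/2)$.*

*(iii) If $\gamma<1$, then $0<Z<\infty$ almost surely, and $t^{-\gamma/2}X_t$ converges in law to $\kappa^{-1}c^{-\gamma/2}Z^{-\gamma}$.*

Thus the exponent $\gamma/(\gamma+1)$ fails for $\gamma<1$, where the dynamics and the environment both contribute to the limit.

## 2. A variational characterization of the height

We use the stack construction of Diaconis and Fulton [DF]. Each site has a rate one Poisson clock with independent uniform marks, and a stack of independent jumps with law $\pi$. When the clock at $x$ rings with a mark below $p_xg(\eta(x))$, a particle leaves by the first unused jump. Almost surely, the state of a site at a given time depends on finitely many rings.

For $f:\mathbf Z^d\to\mathbf Z_+$, let $Nf(x)$ count the jumps that lead to $x$ among the first $f(y)$ entries at $y$, summed over $y$. Then $\eta_t=\eta_0+Nh_t-h_t$.

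**Lemma 2.1.** *Consider a system with this jump rule, in which at most $\xi(x)$ particles are supplied to $x$, initially or later, and in which arriving particles may be discarded. Let $h$ be its height. Suppose that $\xi'\ge\xi+Nf-f$. Let $h'$ be the height of the zero-range process started from $\xi'$, with the same rates and clocks, and with the first $f(x)$ entries of each stack removed. Then $h_s\le f+h'_s$ for all $s$.*

*Proof.* The two configurations satisfy
$$\eta\le\xi+Nh-h,\qquad \eta'\ge\xi+N(f+h')-(f+h').$$
If $h\le f+h'$ near $x$, with equality at $x$, then $\eta(x)\le\eta'(x)$. A jump from $x$ in the first system then forces one in the second. Induction over the finitely many relevant rings completes the proof. $\square$

The next lemma shows that only the density of the initial state matters. Its proof adapts an argument of Rolla, Sidoravicius and Zindy [RSZ] for activated random walks.

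**Lemma 2.2.** *Let $(p,\xi,\xi')$ be jointly stationary and ergodic, with $E\xi(0)<E\xi'(0)<\infty$. The processes started from $\xi$ and $\xi'$ can be coupled so that $h_s\le f+h'_s$ for all $s$, where $f$ is almost surely finite. The same $f$ works if $p_0$ is changed in both dynamics.*

*Proof.* Put $f_0=0$ and
$$A_k=\xi-\xi'+Nf_k-f_k,\qquad f_{k+1}=f_k+1_{\{A_k>0\}},\qquad f=\lim_k f_k.$$
Stationarity gives $ENf_k(0)=Ef_k(0)$, so $EA_k(0)$ is a negative constant.

If $f(x)=\infty$ and $\pi(y)>0$, then $x+y$ receives infinitely many particles, so $f(x+y)=\infty$. These two events have equal probability, and hence coincide almost surely. Therefore $\{f(0)=\infty\}$ is invariant. Adjoining the independent stacks preserves ergodicity, so this event has probability $0$ or $1$.

If the probability were $1$, the nonincreasing sequence $A_k(0)^-$ would reach zero almost surely. Then $EA_k(0)^-\to0$, a contradiction. So $f$ is finite, and $\xi+Nf-f\le\xi'$.

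Given $(p,\xi,\xi')$, the entries left unused by $f_k$ are independent with law $\pi$, by induction on $k$. This passes to the limit, because $f_k(x)$ is eventually constant. Now apply Lemma 2.1. $\square$

The following is the form of solvability that we need.

**Lemma 2.3.** *Freeze the rates. Suppose that $\alpha\ge0$, $0<\lambda(x)<p_x$ and $\lambda\le\alpha+Q\lambda$. Add Poisson arrivals of rate $\alpha$ at each site. Retain each particle arriving at $x$, whether from outside or from another site, with probability $\lambda(x)/(\alpha+Q\lambda(x))$. Then $\bigotimes_x\theta_{\lambda(x)/p_x}$ is invariant, and under it $x$ emits particles at mean rate $\lambda(x)$.*

*Proof.* Restrict to a finite box, and let each outside site $y$ emit a Poisson stream of rate $\lambda(y)$. Then $\lambda$ solves the traffic equations of the resulting open network. Jackson's theorem ([Jac], [Kel, Chapter 2]) says that the product measure is invariant in the box. Finite dependence lets the box increase to $\mathbf Z^d$. Finally, $g$ has mean $z$ under $\theta_z$. $\square$

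In particular, $\bigotimes_x\theta_{c/p_x}$ is invariant for the original process. We also use three standard facts.

First, the basic coupling preserves the order of configurations. In it, each additional particle follows an initial segment of a $\pi$-walk.

Second, $\theta_z$ increases stochastically with $z$. Since $g(n)\ge n/(n+\beta)$ for some integer $\beta$, a comparison of likelihood ratios bounds $\theta_z$ by a sum of $\beta+1$ geometric variables. Hence
$$\sum_n n^r\theta_z(n)\le C_r(1-z)^{-r},\qquad r\ge1.\tag{2.1}$$

Third, let $w_t(x)=\int_0^tp_xg(\eta_s(x))\,ds\le p_xt$. Then $E(h_t(x)-w_t(x))^2\le t$. Write $Q^*\varphi(x)=\sum_y\pi(y)\varphi(x+y)$. For $\varphi\in\ell^1$, which may depend on the rates,
$$\sum_x\varphi(x)\big(\eta_t(x)-\eta_0(x)\big)=\sum_x(Q^*\varphi-\varphi)(x)\,w_t(x)+\mathcal M,\tag{2.2}$$
where the martingale term satisfies
$$E(\mathcal M^2\mid p)\le t\sum_{x,y}\pi(y)\big(\varphi(x+y)-\varphi(x)\big)^2=2t\sum_x\varphi(x)(\varphi-Q^*\varphi)(x).\tag{2.3}$$

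Before the estimates, we explain informally where (1.3) comes from. The height cannot much exceed $p_xt$. The density $\rho+Qh_t-h_t$ should be at least $\rho_c$, and larger only at sites that have been emitting at full rate. For $V=h_t-ct$ these conditions read
$$V(x)=\min\{t(p_x-c),\ a+QV(x)\}.\tag{2.4}$$
Similar obstacle problems govern fluid networks ([CM]) and internal aggregation ([LP]).

We return to the proof, and from now on write $V=V_t$. Equation (2.4) is the dynamic programming equation of (1.3), and $0\le V\le t$. Hence $V(Y_k)+ak$ is a submartingale. It is a martingale up to the first entrance time $\tau$ into the *contact set* $\{x:V(x)=t(p_x-c)\}$. Therefore
$$V(x)=E_x\big[t(p_{Y_\tau}-c)+a\tau\big],\qquad E_x\tau\le V(x)/a.\tag{2.5}$$

Let $Y_0=0$ and $G_n=\sum_{k<n}P(Y_k=0)$. In the three rows of the table, $G_n$ has order $1$, $\sqrt n$ and $\log n$, respectively ([Spi]). Thus $G_{\lceil H\rceil}\asymp H/M$, and $G_{jn}\le C\sqrt j\,G_n$.

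Let $D_n$ be the number of distinct sites among $Y_0,\dots,Y_{n-1}$. Then
$$ED_n\le 2n/G_n,\qquad P\big(D_n\ge n/(4G_n)\big)\ge1/2.\tag{2.6}$$
For the first bound, a site hit before time $n$ has on average at least $G_n$ visits before time $2n$. For the second, the number $I$ of pairs $i,j<n$ with $Y_i=Y_j$ has mean at most $2nG_n$, and $D_n\ge n^2/I$.

**Lemma 2.4.** *Fix $z>0$, and let $\sigma$ be the first $k$ with $Y_k\ne0$ and $p_{Y_k}\le c+z\delta$.*

*(a) For every $r<\infty$, the $L^r$ norms of $\sigma$, $V(0)$ and $\tau$, over both the walk and the rates, are $O(H)$.*

*(b) Let $\chi$ be an i.i.d. field with a finite moment of some order $r>1$. Suppose it is independent of $Y$, though not necessarily of the rates. Then*
$$E\Big|\sum_{k<\tau}\big(\chi(Y_k)-E\chi(0)\big)\Big|=o(H).$$

*Proof.* Let $n=\lceil H\rceil$, and cut the first $j^2n$ times into $j$ blocks of length $jn$. By (2.6), with probability at least $1-2^{-j}$ some block visits at least $c_1\sqrt jM$ sites. Since $F(c+z\delta)\asymp1/M$,
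$$P(\sigma\ge j^2n)\le2^{-j}+Ce^{-c_2\sqrt j}.$$
This bounds $\sigma$, and hence also $V(0)\le zH+aE_0\sigma$.

The sequence $V(Y_k)$ is stationary. Let $V^*=\sup_l l^{-1}\sum_{k<l}V(Y_k)$. The maximal ergodic theorem gives $\|V^*\|_r=O(H)$. For $T=\tau\wedge l$ and $r\ge2$,
$$T^r\le C\sum_{k<T}(k+1)^{r-2}(T-k).$$
Condition the $k$th term on the rates and on the walk up to time $k$. By (2.5) we obtain $ET^r\le CE(T^{r-1}V^*)$. Hölder's inequality gives $\|T\|_r\le C\|V^*\|_r$, and $l\to\infty$ proves (a).

Let $S_l$ be the partial sums in (b). By the ergodic theorem, $S_l/l$ converges almost surely. The limit is zero: for bounded $\chi$ the variance of $S_l/l$ is $O(G_l/l)$, and the general case follows by approximation in $L^1$. By the maximal inequality, $\sup_{l>L}|S_l|/l\to0$ in $L^r$ as $L\to\infty$. Now apply Hölder's inequality and (a) to
$$|S_\tau|\le\max_{l\le L}|S_l|+\tau\sup_{l>L}|S_l|/l.\qquad\square$$

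We next define two initial states that bracket $\eta_0$ in density. Fix $\varepsilon\in(0,1/2)$. Until the end of the proof of Theorem 1, the constants $C$ do not depend on $\varepsilon$. For $s_0>0$, let
$$\bar\lambda(x)=c+(1-\varepsilon)\min(p_x-c,s_0).$$
Using one independent uniform variable per site, generate $\zeta(x)\le\bar\zeta(x)$ with laws $\theta_{c/p_x}$ and $\theta_{\bar\lambda(x)/p_x}$.

Since $p_x-\bar\lambda(x)\ge\varepsilon(p_x-c)$, (2.1) shows that $\bar\zeta(0)\in L^r$ for $r<\gamma$. By dominated convergence we can fix $s_0$ so that $E\bar\zeta(0)\le\rho_c+\varepsilon a/2$.

Obtain $\xi^-$ from $\bar\zeta$ by adding independent Poisson variables of mean $(1-\varepsilon)a$. Obtain $\xi^+$ from $\xi^-$ by adding further ones of mean $2\varepsilon a$. These i.i.d. fields do not depend on $t$, and
$$E\xi^-(0)<\rho<E\xi^+(0)\le\rho+2\varepsilon a.$$
Let $h^\pm$ be the heights of the processes started from $\xi^\pm$, and put
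$$\Delta_\pm=\big(h_t^\pm(0)-ct-V(0)\big)/H.$$

**Lemma 2.5.** $\limsup_{t\to\infty}E(\Delta_+)^+\le C\varepsilon$.

*Proof.* Let $\varphi(y)=E_0\#\{k<\tau:Y_k=y\}$ and $\nu(y)=P_0(Y_\tau=y)$. Then $Q^*\varphi-\varphi=\nu-1_{\{0\}}$. By (2.5),
$$\sum_y\nu(y)w_t(y)\le t\sum_y\nu(y)p_y=ct+V(0)-aE_0\tau.$$
In the basic coupling, the process started from $\xi^+$ dominates the stationary process $\zeta_t$ started from $\zeta$. So (2.2) gives
$$w_t(0)\le ct+V(0)+E_0\sum_{k<\tau}\big(\xi^+(Y_k)-\zeta_t(Y_k)-a\big)+\mathcal M.$$
The pair $(p,\zeta_t)$ has the same law as $(p,\zeta)$. Apply Lemma 2.4 to $\xi^+$ and to $\zeta_t$. It bounds the $L^1$ norm of the term containing the sum by $2\varepsilon aE\tau+o(H)\le C\varepsilon H+o(H)$.

It remains to bound $\mathcal M$. Cut time into blocks of length $n=\lceil H\rceil$. Each block that starts before $\tau$ contributes at most $G_n$ expected visits to the origin. Hence $E\varphi(0)\le G_n(1+E\tau/n)\le CH/M$. By (2.3),
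$$E\mathcal M^2+E\big(h_t^+(0)-w_t(0)\big)^2\le CtH/M=CH^2\delta^{\gamma-1}.$$
This is $o(H^2)$ because $\gamma>1$. $\square$

**Lemma 2.6.** $\liminf_{t\to\infty}E\Delta_-\ge-C\varepsilon$.

*Proof.* Let $\tilde V$ be the value of (1.3) with $p_y-c$ replaced by $\min(p_y-c,s_0)$. Put
$$\lambda=c+(1-\varepsilon)\tilde V/t,\qquad\alpha=(1-\varepsilon)a/t.$$
The analogue of (2.4) gives $\lambda\le\bar\lambda<p$ and $\lambda\le\alpha+Q\lambda$.

Run the network of Lemma 2.3 in equilibrium during $[0,t]$. Its initial state can be generated below $\bar\zeta$. The number of its external arrivals at each site is Poisson with mean $(1-\varepsilon)a$. Its total supply can therefore be coupled below $\xi^-$. Lemma 2.1 with $f=0$ gives
$$Eh_t^-(0)\ge tE\lambda(0)=ct+(1-\varepsilon)E\tilde V(0).$$

To remove the truncation, let $\tilde\tau$ be the optimal time for $\tilde V$. It satisfies $E\tilde\tau\le EV(0)/a\le CH$. The submartingale property gives $V(0)\le E_0[V(Y_{\tilde\tau})+a\tilde\tau]$, and therefore
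$$V(0)-\tilde V(0)\le t\,P_0\big(V(Y_{\tilde\tau})>ts_0\big).$$
The mean of the right side is at most
$$tP(\tilde\tau>t^2)+t(t^2+1)P\big(V(0)>ts_0\big)=O(\delta+t^3\delta^r)$$
for every $r$, by Lemma 2.4. This tends to zero when $r$ is large. Since $EV(0)\le CH$, the lemma follows. $\square$

*Proof of Theorem 1.* By Lemma 2.1 we may take $\Delta_-\le\Delta_+$. The last two lemmas then give
$$E|\Delta_-|\le2E(\Delta_+)^+-E\Delta_-\le C\varepsilon+o(1).$$
Take the i.i.d. field $(p,\xi^-,\xi^+)$ independent of $\eta_0$, so that the two are jointly ergodic. Lemma 2.2 provides one coupling with $h_t\ge h_t^--f$ and another with $h_t\le h_t^++f'$. Neither $f$ nor $f'$ depends on $t$. Markov's inequality yields
$$\limsup_{t\to\infty}P\big(|h_t(0)-ct-V(0)|>2\sqrt\varepsilon H\big)\le C\sqrt\varepsilon,$$
which proves the first assertion.

Lemma 2.4 shows that $V(0)/H$ is tight. By (2.6), the probability that $Y$ meets a rate at most $c+\varepsilon\delta$ by time $H$ is at most $C\varepsilon^\gamma$. Off this event, every stopping rule costs at least $\min(\varepsilon,a)H$. Hence
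$$P\big(V(0)<\min(\varepsilon,a)H/2\big)\le2C\varepsilon^\gamma.\qquad\square$$

The excess mass that the stopping problem assigns to a site is
$$\mu(x)=a+QV(x)-V(x)=\big(a+QV(x)-t(p_x-c)\big)^+.\tag{2.7}$$
It vanishes off the contact set, and $E\mu(0)=a$ by stationarity. We finish this section by comparing it with the true mass at a slow site.

**Proposition 2.7.** *Assume that $Y$ is transient, and set $p_0=c+v\delta$. Then $\eta_t(0)=\mu(0)+o_P(M)$, uniformly for $v$ in compact subsets of $(0,\infty)$.*

*Proof.* We repeat the proof of Theorem 1 at a fixed site $x$, in the modified environment. Stationarity was used in three places.

First, it was used in the bounds on $\tau$ and on $V-\tilde V$. The modified value function is everywhere at most $vH$ plus the original one, so these bounds still hold.

Second, it was used in Lemma 2.4(b). The fields $\xi^\pm$ and $\zeta$ now change at the origin only, where their means are $O(1/\delta)$ for fixed $\varepsilon$. The walk visits the origin at most $G_\infty$ times on average. So the sums change by $O(1/\delta)$ in $L^1$, and $1/\delta=o(H)$.

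Third, it was used in Lemma 2.2. Apply that lemma to the original fields $\xi^\pm$, with the dynamics run in the modified environment. Then change their values at the origin, using the basic coupling. Each added or removed particle changes $h_t(x)$ by at most $G_\infty$ in mean. The total change is again $O(1/\delta)$.

Hence $h_t(x)=ct+V(x)+o_P(H)$ for each fixed $x$. Now take $\varphi=1_{\{0\}}$ in (2.2), and use $H=M\gg\sqrt t$. $\square$

## 3. Extreme rates and condensates

It remains to evaluate $V$ and $\mu$, which depend on the environment alone.

*Proof of Theorem 2 when $b>0$.* By (1.1), the points $(x/M,(p_x-c)/\delta)$ converge in law to $\Pi$ on $\mathbf R\times[0,\infty)$. Couple the environments so that this convergence is almost sure. We prove convergence in probability under this coupling, which gives joint convergence in $s$.

Fix $x$, and let $x_t$ be deterministic integers with $x_t/M\to x$. We claim that almost surely
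$$\frac{V_{st}(x_t)}H\to U(x):=\min_{(y,v)\in\Pi,\ y\le x}\Big(sv+\frac{a(x-y)}b\Big)=\frac{ax-\Phi_s(x)}b.\tag{3.1}$$
By Wald's identity, a stopping time $T$ costs
$$E_{x_t}\big[st(p_{Y_T}-c)+a(x_t-Y_T)/b\big].$$
Stopping at a prescribed site to the left of $x_t$ gives the upper bound in (3.1).

For the lower bound, note that $\max_kY_k-x_t$ has a fixed law with finite mean. So the lower limit is at least the minimum in (3.1), taken over $y\le x+\varepsilon$. Only points in a compact set compete for this minimum, and almost surely none has $y=x$. Letting $\varepsilon\to0$ proves the claim.

Take $\varphi$ in (2.2) to be the indicator of $(x_1M,x_2M]$. Then $Q^*\varphi-\varphi$ is supported on two sites at each end, with total weight $b$ on the left and $-b$ on the right. Also $\mathcal M=O_P(\sqrt t)$. Theorem 1, (3.1) and the ergodic theorem for $\eta_0$ give
$$\frac1M\sum_{x_1M<x\le x_2M}\eta_{st}(x)\to\rho(x_2-x_1)+b\big(U(x_1)-U(x_2)\big)=\rho_c(x_2-x_1)+\Phi_s(x_2)-\Phi_s(x_1).$$
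This proves the vague convergence.

The same summation applied to (2.7), at time $st$, shows that the rescaled masses $\mu(x)/M$ converge to $d\Phi_s$. Fix a bounded interval $I$. Stopping at one slow site to the left of $MI$ shows that, for large $K$, we have $V_{st}\le sKH$ throughout $MI$ with probability close to $1$. So, with probability close to $1$, all contact sites in $MI$ have $(p_x-c)/\delta\in[1/K,K]$.

The expected number of sites in $MI$ with such rates is bounded, and their rescaled positions converge to distinct points. By Proposition 2.7, $\eta_{st}(x)=\mu(x)+o_P(M)$ at all of them. These sites thus produce the atoms of $d\Phi_s$ one by one. The rest of the configuration converges to the atomless measure $\rho_c\,dx$, so its largest occupation number in $MI$ is $o_P(M)$.

Finally, for $s=1$,
$$P(U(0)>z)=\exp\Big(-\kappa\int_0^{bz/a}(z-ay/b)^\gamma dy\Big),$$
which is the stated limit for the height. $\square$

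*Proof of Theorem 2 when $b=0$.* Use the same coupling. Now $E_xY_T=x$ and $E_xY_T^2=x^2+E_xT$, so
$$V_{st}(x)+ax^2=\inf_TE_x\psi(Y_T),\qquad\psi(y)=st(p_y-c)+ay^2.$$
This is the greatest convex minorant of $\psi$. Indeed, Jensen's inequality gives one bound, and stopping at the two neighboring vertices of the minorant gives the other.

Rescale space by $M$ and height by $H=M^2$. The minorants lie above $ax^2$ and are locally bounded above, uniformly for large $t$. So their supporting lines over a compact interval have bounded coefficients. As all points lie above the parabola, such lines can touch only points in a compact set. It follows that
$$V_{st}(x_t)/H\to U(x):=C_s(x)-ax^2.$$

Let $\phi$ be continuous and piecewise linear, with compact support and corners $x_i$. Let $\varphi$ interpolate linearly the values $\phi(x_i)$ at the integers $\lfloor x_iM\rfloor$. Then $Q^*\varphi-\varphi$ is supported on these integers and sums to zero. Its value at the $i$th one is $(2M)^{-1}$ times the jump of $\phi'$ at $x_i$, up to $o(1/M)$. By (2.3),
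$$E\mathcal M^2\le Ct/M=CM^{1+1/\gamma}=o(M^2).$$
So (2.2) and Theorem 1 give
$$\frac1M\sum_x\varphi(x)\eta_{st}(x)\to\rho\int\phi\,dx+\frac12\int U\,d\phi'=\int\phi\,(\rho_c\,dx+d\Phi_s).$$
Since $\varphi-\phi(\cdot/M)\to0$ uniformly, and such $\phi$ determine vague convergence, the proof is complete. $\square$

*Proof of Theorem 3.* We bound $V$ and $\mu$ from above, and then use $E\mu(0)=a$ to show that the bounds are sharp.

Take $\sigma$ from Lemma 2.4 with $z=z_*$, and let $S=\big(t(p_{Y_\sigma}-c)+a\sigma\big)/H$. We have $D_n/n\to q$ in probability ([Spi, §4]). Hence $\sigma/H$ converges in law to an exponential variable of rate $q\kappa z_*^\gamma$. Also $(p_{Y_\sigma}-c)/\delta$ converges to the law with density $\gamma v^{\gamma-1}z_*^{-\gamma}$ on $(0,z_*)$. All moments of $S$ are bounded, so
$$ES\to\frac{\gamma z_*}{\gamma+1}+\frac a{q\kappa z_*^\gamma}=z_*.$$

Run two independent walks in the same environment, with costs $S$ and $S'$. For a transient walk with $d\ge2$, the probability of ever hitting $y$ tends to zero as $|y|\to\infty$ ([Spi, §24]). So, for fixed $K$, the mean number of sites visited by both walks before time $KH$ is
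$$\sum_yP(Y\text{ hits }y\text{ before }KH)^2=o(H).$$
Give the second walk independent copies of the rates at these common sites. With probability tending to $1$, all of these rates, old and new, exceed $c+z_*\delta$. The replacement then has no effect before time $KH$.

As $K$ is arbitrary, $S$ and $S'$ are asymptotically independent. Hence $E(E_0S)^2=ESS'\to z_*^2$, and $E_0S\to z_*$ in $L^2$. Consequently, for each fixed $y$,
$$V(y)\le(z_*+o_P(1))H.\tag{3.2}$$

Now set $p_0=c+v\delta$, with $v$ in a bounded set. With probability tending to $1$ this lowers $p_0$, so (3.2) remains valid. Let $T$ be the minimum of a fixed $n\ge1$ and the first return time to $0$. If $\mu(0)>0$, then $V(0)=vH$, and the submartingale property gives
$$\mu(0)\le E_0\big[V(Y_T)+aT\big]-vH\le P(Y_T\ne0)(z_*-v)^+H+o_P(H).$$
Letting $n\to\infty$, we obtain
$$\mu(0)/H\le q(z_*-v)^++o_P(1).\tag{3.3}$$

Let $V^\circ$ be the value of (1.3) when stopping at the origin is forbidden. It does not depend on $p_0$. Since $V\le V^\circ$ and $V^\circ(0)=a+QV^\circ(0)$,
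$$\mu(0)\le\big(V^\circ(0)-vH\big)^+.\tag{3.4}$$
By Lemma 2.4, all moments of $V^\circ(0)/H$ are bounded. So $\mu(0)/H$ is uniformly integrable, and its mean $E^v\mu(0)/H$ for given $v$ is at most $C_r(1+v)^{-r}$ for every $r$.

The measures $d\nu_t(v)=H\,dF(c+v\delta)$ converge vaguely on $[0,\infty)$ to $\kappa\gamma v^{\gamma-1}dv$, and $\nu_t[0,v]\le Cv^\gamma$. Put $\Theta=\mu(0)/H-q(z_*-v)^+$. By (3.3) and the bounds just obtained, $\int E^v\Theta^+d\nu_t\to0$. The identity $E\mu(0)=a$ and the choice of $z_*$ give $\int E^v\Theta\,d\nu_t\to0$. Therefore
$$\int E^v|\Theta|\,d\nu_t\to0.$$

By (2.7), $\mu(0)$ is nonincreasing in $v$, because $V$ is $1$-Lipschitz in $vH$. The function $q(z_*-v)^+$ is continuous, and the limit of $\nu_t$ charges every interval. It follows that $\Theta\to0$ in probability for every fixed $v>0$. Proposition 2.7 now gives the assertion about $\eta_t(0)$.

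For $v<z_*$ the limit of $\mu(0)/H$ is positive, so (3.4) forces $P(V^\circ(0)>vH)\to1$. In the unmodified environment, $V(0)=V^\circ(0)$ unless the origin is a contact site. That event has probability tending to zero, since $V(0)=O_P(H)$ and $H=o(t)$. Together with (3.2), this gives $V(0)/H\to z_*$. Theorem 1 completes the proof. $\square$

## 4. Rearrangement of the rates and the outflow from a jam

In this section $\gamma>0$ is arbitrary. Let $T(m,n)$ be the time of the $m$th jump of particle $n$. It is the maximal weight of an up-right path from $(1,1)$ to $(m,n)$, where $(i,j)$ has weight $e_{ij}/p_j$ and the $e_{ij}$ are independent unit exponentials. Thus
$$\{X_t\ge n\}=\{T(m,n)\le t\},\qquad m=\lfloor ct\rfloor+n.\tag{4.1}$$

**Lemma 4.1.** *Given the rates, the law of $T(m,n)$ is unchanged by permutations of $p_1,\dots,p_n$.*

*Proof.* $T(m,n)$ is the $m$th departure time from $n$ initially empty exponential queues in series, when $m$ customers arrive at time zero. By Weber's theorem [Web], the law of the departure process from such queues does not depend on their order. $\square$

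This is the counterpart of Lemma 2.2 of [GTW1]. Write $p_{(1)}\le\dots\le p_{(n)}$ for the sorted rates. For a given $k$, put the rates $p_{(k)},\dots,p_{(1)}$ in rows $1,\dots,k$, in this order. The slowest row then lies directly below the set $J$ of remaining rows.

Extend the array to columns $i\le0$. Let $T_J(l,m)$ be the passage time across the rows $J$ and the columns $l,\dots,m$. Define
$$W_J(\lambda)=\sup_{l\le m}\Big(T_J(l,m)-\frac1\lambda\sum_{i=l+1}^me_{ik}\Big).\tag{4.2}$$
For $\lambda<\min_Jp_j$, this is the equilibrium sojourn time in the queues $J$, fed by Poisson arrivals of rate $\lambda$. It is therefore distributed as a sum of independent exponentials with rates $p_j-\lambda$, $j\in J$ ([Kel, §2.2]). Let $W_J'$ be the maximum in (4.2) over $1\le l\le m$ only, with $\lambda=p_{(1)}$.

**Lemma 4.2.** *In this arrangement,*
$$0\le T(m,n)-T(m,k)\le W_J'\le W_J(p_{(1)}).$$
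*The middle inequality is an equality when $k=1$.*

*Proof.* We have $T(m,n)=\max_{1\le l\le m}\big(T(l,k)+T_J(l,m)\big)$. Extending a path along row $k$ gives
$$T(m,k)\ge T(l,k)+\sum_{i=l+1}^me_{ik}/p_{(1)},$$
with equality when $k=1$. $\square$

Let $L$ be $t^{\gamma/(\gamma+1)}$, $\sqrt{t/\log t}$ or $t^{\gamma/2}$ in the three cases of Theorem 4. In this section put
$$\delta=L^{-1/\gamma},\qquad H=t\delta,\qquad n=\lceil xL\rceil.$$
By (1.1), the variables $(p_{(j)}-c)/\delta$ converge jointly in law to $v_j=(\Gamma_j/(\kappa x))^{1/\gamma}$.

*Proof of Theorem 4 when $\gamma\ge1$.* Here $H\delta=H^2/t$ is at least $\log t$ for large $t$. Let $\omega=\log\log t$, and let $J_0$ consist of the rows with $p_j>c+2\omega\delta$. Put $\beta=\langle(p-c)^{-1}\rangle$ if $\gamma>1$, and $\beta=\kappa/2$ if $\gamma=1$.

The sum $\sum_{J_0}(p_j-c)^{-1}$ has mean asymptotic to $x\beta H$. For $\gamma=1$ this follows by integration by parts, which gives
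$$\big\langle(p-c)^{-1}1_{\{p>c+2\omega\delta\}}\big\rangle\sim\kappa\log(1/\delta)\sim\tfrac\kappa2\log t.$$
Each term is at most $1/\delta$, so the variance of the sum is $O(H/\delta)=o(H^2)$. Replacing $c$ by $p_{(1)}$ changes the sum by a factor $1+O_P(1/\omega)$. The conditional variance of $W_{J_0}(p_{(1)})$ is likewise $O_P(H/\delta)$. Hence
$$W_{J_0}(p_{(1)})/H\to x\beta\quad\text{in probability}.\tag{4.3}$$

Take $k=1$, and note that $T(m,1)=m/p_{(1)}+O_P(\sqrt t)$. There are $O_P(\omega^\gamma)$ rows in $J\setminus J_0$. Each adds at most $(p_{(2)}-p_{(1)})^{-1}=O_P(1/\delta)$ to the conditional mean of $W_J(p_{(1)})$. Their total contribution is $o_P(H)$. Lemma 4.2 and (4.3) give
$$T(m,n)\le m/p_{(1)}+x\beta H+o_P(H).\tag{4.4}$$

For the reverse bound, delete the rows in $J\setminus J_0$. This decreases the passage time, which becomes $T(m,1)+W'_{J_0}$. Let $\lambda'=c+\omega\delta$, so that $p_{(1)}<\lambda'$ with probability tending to $1$. On this event, every term with $l\le0$ in $W_{J_0}(p_{(1)})$ is at most
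$$W_{J_0}(\lambda')-\Big(\frac1{p_{(1)}}-\frac1{\lambda'}\Big)\sum_{i=1}^me_{i1}.$$
The first quantity has conditional mean at most $2\sum_{J_0}(p_j-c)^{-1}=O_P(H)$. The subtracted quantity is $(1+o_P(1))\,\omega H/c$. So, with probability tending to $1$, all these terms are negative and $W'_{J_0}=W_{J_0}(p_{(1)})$. By (4.3), equality holds in (4.4).

Expanding $m/p_{(1)}$, we find that $c\,(T(m,n)-t)/H$ converges in law to
$$x\big(c\beta+1_{\{\gamma>1\}}\big)-v_1.$$
Since $P(v_1\ge v)=e^{-\kappa xv^\gamma}$, (4.1) gives (i) and (ii). $\square$

*Proof of Theorem 4 when $\gamma<1$.* Now $H=1/\delta=\sqrt t$ and $n=o(\sqrt t)$. For $y>0$, let
$$\Lambda_k(y)=\max_{0=s_0\le\dots\le s_k=1}\ \sum_{j\le k}\Big(B_j(s_j)-B_j(s_{j-1})-y\Gamma_j^{1/\gamma}(s_j-s_{j-1})\Big).$$
This increases with $k$ to a limit $\Lambda(y)$.

Take the row with rate $p_{(j)}$, sum its weights up to column $sm$, subtract $st$, and multiply by $\sqrt{c/t}$. By Donsker's theorem, the result converges to $B_j(s)-sv_j/\sqrt c$, jointly for $j\le k$. As in [GW], the continuous mapping theorem gives
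$$\sqrt{c/t}\,\big(T(m,k)-t\big)\to\Lambda_k(y)\quad\text{in law},\qquad y=c^{-1/2}(\kappa x)^{-1/\gamma}.\tag{4.5}$$
Here we have reversed time to restore the order of the rows.

Suppose that $p_{(1)}\le c+K\delta$ and $p_{(k+1)}>c+2K\delta$. Then Lemma 4.2 gives
$$E\big(T(m,n)-T(m,k)\mid p\big)\le2\sum_{j\le n}\frac{1_{\{p_j>c+2K\delta\}}}{p_j-c}.$$
By (1.1), the right side has mean at most $Cn(K\delta)^{\gamma-1}\le C'K^{\gamma-1}\sqrt t$. The two conditions hold with probability close to $1$ if we choose first $K$ and then $k$ large. So, for every $\varepsilon>0$,
$$\lim_{k\to\infty}\limsup_{t\to\infty}P\big(T(m,n)-T(m,k)>\varepsilon\sqrt t\,\big)=0.$$

By Lemma 4.1, the law of $T(m,n)$ does not depend on $k$. It follows from (4.5) that $\sqrt{c/t}\,(T(m,n)-t)$ is tight. Hence $\Lambda(y)$ is almost surely finite and is the limit in law of these variables. As $x$ is arbitrary, $\Lambda(y)$ is finite for every $y>0$.

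The denominator in the definition of $Z$ is at least $\Gamma_1^{1/\gamma}$. Hence
$$Z\le1+\Lambda(1)^+\,\Gamma_1^{-1/\gamma}<\infty.$$
Also $Z>0$, because some $B_j(1)$ is positive. Finally, $Z<y$ implies $\Lambda(y)<0$, and $\Lambda(y)\le0$ implies $Z\le y$. By (4.1),
$$P(Z<y)\le\liminf_{t\to\infty}P(X_t\ge xL)\le\limsup_{t\to\infty}P(X_t\ge xL)\le P(Z\le y).$$
Since $Z\le y$ is equivalent to $\kappa^{-1}c^{-\gamma/2}Z^{-\gamma}\ge x$, this proves (iii). $\square$

**Remark 1.** In Theorems 1–3, the function $g$ and the initial law enter the limits only through $\rho_c$ and $\rho$. In particular, no concavity of $g$ is needed.

**Remark 2.** Theorem 1 covers every finite range kernel. We have not computed the limiting masses for driftless kernels in $d=2$, or for jumps beyond nearest neighbors in $d=1$. The critical density $\rho=\rho_c$ is not treated.
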